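# Cut-and-Paste on Strings and Forests with Polylogarithmic Redundancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Balanced search trees let one cut a string anywhere, paste the pieces in a new order, and compare substrings, all in polylogarithmic time. Applied to parenthesis sequences, they also link and cut the trees of a forest. Known succinct data structures with these operations spend $n/\operatorname{polylog} n$ redundant bits on pointers and block boundaries.

We show that polylogarithmic redundancy suffices. Over polynomially many operations, we maintain an $n$-bit string in $n+\operatorname{polylog} n$ bits under arbitrary substring moves, with rank, range-minimum and substring-equality queries. Operations take polylogarithmic expected time and succeed with high probability. It follows that an ordered forest with link and cut fits in $2n+\operatorname{polylog} n$ bits. Starting from the *adapters* of Li, Liang, Yu and Zhou, we build a memory in which variable-size data structures can be joined and separated without storing pointers.

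## 1 Introduction

Cutting a sequence and pasting the pieces in a new order is a basic operation on data. It is what an editor does to a document, and what link and cut do to the Euler tour of a forest. We study a bit string $x$, of current length $n$, under the following operations.

- **Insert** and **Delete** add or remove one bit at a given position.
- **Move** removes a given substring, of any length, and reinserts it at a given position.
- **Equal** reports whether two given substrings are the same.
- **Summary** returns the *summary* $(\ell,e,d)$ of a given substring. Here $\ell$ is its length, the *excess* $e$ is its number of ones minus its number of zeros, and the *drop* $d\ge0$ is the negative of the smallest excess of a prefix.

Access, rank, select, parenthesis matching and longest common prefix queries all reduce to the last two operations by binary search.

The textbook solution is a balanced tree with blocks of $x$ at its leaves. With comparisons, this is the non-persistent form of the *dynamic strings* problem [ST94, MSU97, GKK+18]. A data structure occupying $n+R$ bits is said to have *redundancy* $R$. Navarro and Sadakane [NS14] attach and detach subtrees of a succinct forest in $O(\log^{1+\epsilon}n)$ time with redundancy $O(n\log\log n/\log n)$. Longer blocks reduce the redundancy and slow the updates in proportion, so polylogarithmic time leaves $R=n/\operatorname{polylog} n$.

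Much smaller redundancy is known for static data [Păt08, Pre18], and for arrays whose entries change in place [LLYZ23]. For sequences, the bound of [LLYZ23] is $n\operatorname{poly}(\log\log n)/\log^2 n$, even though only single symbols are inserted and deleted. Kuszmaul, Liang and Zhou [KLZ25] call the cost of recording a changing tree the *tree-structure bottleneck*. They bypass it for ordered sets, and leave open whether dynamic sequences can have very low redundancy. Later work on sets and arrays [Dom26, BHK+26] also concerns updates to one element at a time.

Move presents a second obstacle. There is no time to copy the moved bits, so it seems that pointers must record where they belong, and every region of the string must be ready to be pointed at. Does fast cut-and-paste therefore require nearly linear redundancy? Our main result is that it does not.

**Theorem 1.1.** *There is a randomized data structure for the word RAM with $\Theta(\log N)$-bit words with the following guarantee. Fix any sequence of at most $N$ of the above operations, starting from the empty string. Conditioned on an event of probability at least $1-1/N$, all answers are correct, each operation takes $\operatorname{polylog} N$ expected time, and at every moment only the first $n+\operatorname{polylog} N$ bits of memory are in use.*

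The space bound includes random seeds and working space, and there are no lookup tables. Strings of $O(\log N)$-bit symbols are covered by writing the symbols in binary. Writing a forest as balanced parentheses gives the next result. The information-theoretic minimum there is $2n-\Theta(\log n)$ bits.

**Theorem 1.2.** *With the same guarantees, an ordered forest with $n$ nodes, named by their preorder numbers, can be maintained in $2n+\operatorname{polylog} N$ bits. The updates are node insertion, node deletion, link and cut. The queries are root, parent, first child, next sibling, depth, subtree size, level ancestor, lowest common ancestor, and equality of subtrees.*

Time $\Omega(\log n/\log\log n)$ is necessary regardless of space [FS89]. We do not optimize our exponents, and they are large. We also do not treat adaptive adversaries, or compression below $n$ bits.

Our starting point is the dynamic matching of Li, Liang, Yu and Zhou [LLYZ24], whose predecessors appear in [BKP+22, LLYZ23]. It matches balls to bins in logarithmically many rounds, and a change to the input does not grow from one round to the next. This yields *adapters*, which store resizable memories together with no redundancy and can be nested at additive cost. We use adapters to build a stronger memory (Lemma 5.1), in which whole components can also be regrouped in polylogarithmic time. That lemma is independent of strings and may have other uses.

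### 1.1 Organization

Section 2 outlines the construction. Section 3 presents adapters and our storage model. Section 4 encodes strings in this model. Section 5 implements the model with fast regrouping and proves both theorems. The appendices contain the counting algorithms and the hash family.

## 2 Overview

We first recall how a succinct augmented tree is stored [Păt08, LLYZ23]. Each subtree is encoded as a short number, its *spill*, and a long memory. A parent compresses the spills and labels of its children, and joins their memories with an adapter. The whole structure is thus a nest of pairs, which we call a *term*. The shape of the term is never written down, because the decoder learns it on the way from the root.

### 2.1 A Tree Determined by the Content

We cannot afford to remember where the string was cut. We therefore cut at occurrences of special words, called *markers*, and arrange the occurrences in a treap [SA96] with hashed priorities. Compressing a treap whose shape is determined by its data is the approach of [KLZ25] for sets.

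Unlike a set, a string may repeat a marker many times, or have no marker for a long stretch. Such regions are compressible, and the bits saved there pay for ordinary balanced trees. The result is a term of $n+O(\log N)$ bits, on which every operation takes apart and reassembles only polylogarithmically many pairs.

With adapters, a subterm must be copied when its place in the term changes. We show that a single-bit edit copies few bits in expectation. A Move may copy $\Omega(n)$.

### 2.2 Pointers without Redundancy

To avoid copying, we pack the bits of a term into perfect binary trees with one word per node. Joining two terms then resembles adding two binary numbers. It remains to store these trees without pointers.

We replace the word at each node by a *key* of the same length, obtained by adding a hash of the children's keys. The key is a fingerprint of the subtree, and no information is lost. On each level, we list the pairs of siblings in the order of their parents' keys. To find the children of a node, we count the keys on its level that are smaller than its own.

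When a node receives a new parent, its key moves within one list. The multiset of keys on its level stays the same, so *none of its descendants move*. The lists therefore need only single-entry edits, which adapters can handle. We use the string encoding twice: once over adapters to store these lists, and once over the lists to store $x$.

## 3 Adapters

Throughout, $N$ is a sufficiently large power of two, and "polylog" means $\operatorname{polylog} N$. All memories have at most $2N$ bits and are addressed by bit.

### 3.1 Dynamic Matching

To store memories of sizes $a$ and $b$ in the addresses $[0,a+b)$, we leave the first in $[0,a)$. We then match the addresses $[0,b)$ of the second (the *balls*) with $[a,a+b)$ (the *bins*). The matchings in [LLYZ23, LLYZ24] are evaluated by lookup tables, so we use the following variant.

*For $t=\log(2N),\dots,1,0$, match every remaining ball to the remaining bin congruent to it modulo $2^t$, if there is one.*

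**Lemma 3.1.** *This rule defines a bijection that depends only on $(a,b)$, is the identity when $a=0$, and can be evaluated in polylog time. If $a$ or $b$ changes by one, then $O(\log N)$ balls change bins, and they can be listed in polylog time.*

*Proof.* We claim that before round $t$, the remaining balls and the remaining bins form intervals of a common length $m\le2^t$. Let $o\in[0,2^t)$ be the first bin minus the first ball, modulo $2^t$. Number the balls from $0$. Ball $i$ survives the round exactly when
$$\max(0,\,o+m-2^t)\le i<\min(o,m).$$
These balls form an interval of length at most $\min(m,2^t-m)\le2^{t-1}$, and the bins behave symmetrically. The claim follows, and nothing survives round $0$. Each round translates at most two intervals. Hence a matching consists of $O(\log N)$ translated intervals, and matchings can be evaluated and compared in polylog time.

Now compare the runs before and after a change. Their inputs differ in at most two elements. In any round, a residue class contains at most one ball and one bin, and has at most one survivor. If the runs differ in zero elements of a class, or in one, then so do their survivors. Otherwise the survivors differ in at most two elements. Thus the runs differ in at most two elements in every round, and each round changes $O(1)$ matched pairs. ∎

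### 3.2 The Term Model

A *term* is the empty term $\varnothing$, a bit, or an ordered pair $(X,Y)$ of terms. We identify $(X,\varnothing)$ and $(\varnothing,X)$ with $X$. The size $|X|$ is the number of bits in $X$. For a bit string $a$, we write $a\cdot X$ for the term $(a_1,(a_2,(\dots,X)))$.

An algorithm holds some terms and knows their sizes. In one *step* it may:

- create, read or discard a single bit;
- replace $X$ and $Y$ by $(X,Y)$; or
- replace $(X,Y)$ by $X$ and $Y$, **provided that it supplies $|X|$**.

A *rewrite* is a sequence of steps that begins and ends with a single term. Its *parts* are the subterms of the old term, of size at least two, that it obtains and never takes apart. Each part appears once in the new term.

**Definition 3.2.** A set of parts is *stationary* if erasing everything else from the old term and from the new term leaves the same expression in these parts. A rewrite has *displacement* at most $\Delta$ if the parts outside some stationary set have total size at most $\Delta$.

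### 3.3 Storing Terms with Adapters

**Lemma 3.3.** *A term $X$ can be stored in exactly $|X|$ bits, so that a rewrite with polylog steps and displacement $\Delta$ takes $(1+\Delta)\cdot\mathrm{polylog}$ time. During the rewrite, the space is at most the larger of the old and new sizes, plus polylog.*

*Proof.* Store $(X,Y)$ by applying Lemma 3.1 to the memories of $X$ and $Y$. Pairing with an empty memory does not change the layout.

Consider an expression with polylog many leaves, whose sizes are kept in working space. We access a bit of a leaf by translating its address through the enclosing adapters. To append a bit to a leaf, we enlarge each enclosing memory by one, outermost first. Each of them relocates $O(\log N)$ bits. A relocation is only a read and a write, so it causes no further relocations. Appending therefore takes polylog time, as does removing the last bit of a leaf.

We first simulate the rewrite without writing, recording new bits and pairs in working space. This gives the old and new terms as expressions in parts and single bits. Remove the single bits of the old expression. For each non-stationary part, pair the whole expression with a new empty memory, and transfer the part into that memory by removing and appending bits.

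Apart from these temporary memories, what remains is the common expression of Definition 3.2. We may regard it as the new expression with some leaves empty. Transfer the parts into their new leaves, and append the new single bits. Each transferred memory has been reversed twice, so it is unchanged. ∎

## 4 Encoding Strings as Terms

**Parameters.** Let $D=20\log N$ and $\lambda=c\log^2N$, for a large integer constant $c$. Let $\kappa=2\lambda$ and $L=4\lambda$.

### 4.1 Markers and the Parse Tree

A *primitive Dyck word* has excess $0$, and each of its nonempty proper prefixes has positive excess. There are $\Theta(2^L/L^{3/2})$ such words of length $L$. Let $Q$ be the largest power of four not exceeding their number. The lexicographically first $Q$ of them are the *markers*. Put $\rho=Q/2^L=\Theta(L^{-3/2})$ and $G=L\lceil\lambda/\rho\rceil$.

Every marker has summary $(L,0,0)$. Two occurrences of markers never overlap, since every nonempty proper suffix of a marker has negative excess. (Dyck words are a known source of non-overlapping codes [BPP12].) A string with no marker is a *gap*. It is *short* if its length is less than $2G$, and *long* otherwise.

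A bijection $\pi$ from the markers to $[0,Q)$ assigns *priorities*. The *parse tree* $T(z)$ of a gap $z$ is a single leaf. For any other $z$, let $u$ be its marker of highest priority, and write
$$z=c_0\,u\,c_1\,u\cdots u\,c_j,$$
where no $c_i$ contains $u$. The root of $T(z)$ has marker $u$ and subtrees $T(c_0),\dots,T(c_j)$. It is *binary* if $j=1$, and a *fan* if $j\ge2$. We identify nodes with their strings.

A *record* of a sequence of markers is an entry of higher priority than all earlier entries. The *record pattern* of several sequences consists of the positions of their records and the relative order of all these records. Appendix B proves the following.

**Lemma 4.1.** *One can sample $\pi$ from a polylog-bit seed, and evaluate $\pi$ and $\pi^{-1}$ in polylog time, so that the following holds for any three fixed sequences of at most $N$ markers. Their record pattern is within statistical distance $N^{-10}$ of its distribution under a uniformly random $\pi$. With probability at least $1-N^{-10}$, each has at most $D$ records.*

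Our operations form $O(N)$ strings in total, all independent of $\pi$. Scan the markers of each string, from each position, in both directions. We declare *failure* if some scan has more than $D$ records. This has probability $O(N^{-8})$, and we exclude it from now on. The marker of every ancestor of a leaf is a record in one of the two scans from that leaf. Hence all parse trees have depth at most $2D$.

### 4.2 Inductive Encoding of Typical Subtrees

For a summary $s=(\ell,e,d)$ and $0\le v\le Q$, let $\mu_v(s)$ be the probability that a uniform $\ell$-bit string has summary $s$ and has no marker of priority $v$ or higher.

For $\ell\ge L$, a *rule* for $s$ is an integer tuple
$$r=(v,p,e_0,d_0,d_1)\in[0,Q)\times[0,\ell-L]\times[-N,N]\times[0,N]^2.$$
It describes a binary node of priority $v$ whose children have summaries $s_0=(p,e_0,d_0)$ and $s_1=(\ell-L-p,\,e-e_0,\,d_1)$. Its *mass* is
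$$m(r)=2^{-L}\mu_v(s_0)\,\mu_v(s_1)$$
if $d=\max(d_0,d_1-e_0)$, and $0$ otherwise. Since markers do not overlap, $m(r)$ is the probability that a uniform string has summary $s$ and is such a node.

Number the rules lexicographically from $0$ to $H-1$; note that $H\le2^{2L}$. For a rule $r$ of priority $v$, let $C(r)$ be $\mu_v(s)$ plus the masses of the earlier rules of priority $v$. Set $C(H)=\mu_Q(s)$. Different rules describe disjoint sets of strings, so
$$C(0)=\mu_0(s),\qquad C(r)+m(r)\le C(r+1)\le\mu_{v+1}(s).\tag{1}$$
The next lemma is proved in Appendix A.

**Lemma 4.2.** *The numbers $\mu_v(s)$ and $C(r)$ can be approximated within $\eta=2^{-5L}$ in deterministic polylog time. The short gaps with a given summary can be counted, ranked and unranked in polylog time.*

Write $\tilde\mu$ for the computed approximation of $\mu$. Call $(v,s)$ *typical* if $\tilde\mu_v(s)\ge2^{-\lambda}$.

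**Definition 4.3.** A short gap is *packable*. A binary node of priority $v$ is packable if both children are packable and both $(v,s_0)$ and $(v,s_1)$ are typical. No other node is packable.

We encode packable nodes in the spillover representation of [Păt08]. Let $M(\ell)=\max(\ell-\kappa,0)$, $\varepsilon=N^{-2}$, and $\gamma(\ell)=1+\varepsilon\ell^2$. Then $\gamma(\ell_0)\gamma(\ell_1)\le\gamma(\ell_0+\ell_1)\le2$ whenever $\ell_0+\ell_1\le N$.

**Lemma 4.4.** *Every packable $z$ with summary $s=(\ell,e,d)$ has a code that depends only on $z$ and $\pi$. The code consists of a term $\mathrm{body}(z)$ of size $M(\ell)$ and an integer spill $k(z)\ge0$, where*
$$k(z)<2^{\ell-M(\ell)}\gamma(\ell)\,\mu_v(s)\quad\text{for every }v\text{ exceeding all priorities in }z.\tag{2}$$
*For a binary node, $\mathrm{body}(z)=a\cdot(\mathrm{body}(c_0),\mathrm{body}(c_1))$ with $|a|=O(L)$. Given $s$, polylog steps and time suffice to convert the code into the gap $z$, or into the marker and the children's summaries and codes, and to convert back.*

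*Proof.* We use induction on the parse tree.

**Base case.** For a gap, let $\tau<2^\ell\mu_0(s)$ be its rank among the gaps with summary $s$. The body consists of the low $M(\ell)$ bits of $\tau$, most significant first, and $k=\lfloor\tau/2^{M(\ell)}\rfloor$. This satisfies (2).

Now let $z$ be binary, with rule $r$, priority $v$, and children of lengths $\ell_0,\ell_1$ and spills $k_0,k_1$.

**Step 1: Bound the children's spills.** Let $Z_i=2^{\ell_i-M(\ell_i)}\mu_v(s_i)$. If $\ell_i\le\kappa$, the child is a gap and $Z_i$ is a positive integer; set $K_i=Z_i$. Otherwise $Z_i\ge2^{\lambda-1}$ by typicality; set $K_i=\lceil2^\kappa\gamma(\ell_i)(\tilde\mu_v(s_i)+\eta)\rceil$. In both cases
$$k_i<K_i\le(1+\varepsilon)\gamma(\ell_i)Z_i.$$
Let $h=M(\ell)-M(\ell_0)-M(\ell_1)$, which lies in $[L-\kappa,L+\kappa]$. Then $Z_0Z_1=2^{\kappa+h}m(r)$. Put $\gamma'=\gamma(\ell)-\varepsilon$. Since $\gamma(\ell)\ge\gamma(\ell-L)+\varepsilon L^2$, we have
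$$K_0K_1\le(\gamma(\ell-L)+6\varepsilon)Z_0Z_1\le(\gamma'-\varepsilon)Z_0Z_1.\tag{3}$$

**Step 2: Give each rule an interval.** Let $\tilde C(r)$ be the approximation of $C(r)$ plus $(2r+1)\eta$. Then $C(r)\le\tilde C(r)\le C(r)+4\eta H$, and (1) gives $\tilde C(r+1)-\tilde C(r)\ge m(r)$. Define the disjoint intervals
$$J_{\rm gap}=[0,\gamma'\tilde C(0)),\qquad J_r=[\gamma'\tilde C(r),\,\gamma'\tilde C(r+1)).$$

**Step 3: Encode.** Set
$$\tau=\lceil2^{\kappa+h}\gamma'\tilde C(r)\rceil+k_0K_1+k_1,\qquad\xi=\tau/2^{\kappa+h}.$$
Let $a$ be the low $h$ bits of $\tau$, most significant first, and let $k=\lfloor\tau/2^h\rfloor$. By (3), $\xi\in J_r$. If some child has a nonempty body, then $\varepsilon Z_0Z_1\ge1$, and (3) gives the stronger statement
$$[\xi,\ \xi+2^{-\kappa-h})\subseteq J_r.\tag{4}$$
For any $v'>v$, we have $\mu_{v'}(s)\ge m(r)\ge2^{-L-2\lambda-2}\ge8\eta H/\varepsilon$. Together with (1), this yields
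$$k\le2^\kappa\xi<2^\kappa\gamma'(\mu_{v'}(s)+4\eta H)\le2^\kappa\gamma(\ell)\mu_{v'}(s),$$
which is (2).

**Step 4: Decode.** If $\ell<L$, the string is a gap. Otherwise, observe that a gap also corresponds to a point $\xi=\tau/2^\ell$, which lies in $J_{\rm gap}$. The spill and the first $j$ bits of the body specify a dyadic interval of length $2^{-\kappa-j}$ containing $\xi$. We remove bits one at a time, until this interval lies inside one of the intervals of Step 2 or the body is exhausted. Each test is a binary search over the rules.

By (4), we never remove a bit of a child's body. If the body is exhausted, we know $\xi$ exactly. In either case we learn which interval contains $\xi$. For a gap, we read the rest of $\tau$ and unrank it. For a rule, we compute $h,K_0,K_1$, read the rest of $a$, and recover $k_0$ and $k_1$. We then separate the two bodies by supplying $M(\ell_0)$. The marker is $\pi^{-1}(v)$. ∎

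### 4.3 Construction of the Whole Term

**The pool.** The *pool* holds nonempty terms under $O(\log N)$-bit names. It is a binary trie on the names. An empty subtrie is $\varnothing$. Any other internal node is a term $a\cdot(X_0,X_1)$, where $a$ records the sizes and entry counts of the two subtries. The overhead is $O(\log^2N)$ bits per entry. Taking out an entry, putting one in, and finding an unused name each take polylog steps.

**Lists.** A *list* is a sequence of pool entries, called *items*, indexed by an ordinary AVL tree. The AVL nodes are also pool entries, of $O(\log N)$ bits each. Each stores the summary of the substring spanned by its items, including the markers between them. Lists can be searched by position, split and joined in polylog steps. These operations do not touch the items.

**Nodes.** The term $\mathrm{rep}(z)$ starts with a self-delimiting *head*, which contains the summary of $z$ and specifies one of three formats.

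1. *Packed*, if $z$ is packable. The head also contains the bit length of the spill, and the spill without leading zeros. It is followed by $\mathrm{body}(z)$.
2. *Open*, if $z$ is binary and not packable. The head also contains the marker and $|\mathrm{rep}(c_0)|$. It is followed by $(\mathrm{rep}(c_0),\mathrm{rep}(c_1))$.
3. *Listed*, if $z$ is a fan or a long gap. The head contains the name of a list, and nothing follows it. For a fan, the head also contains one copy of the marker, and the items are the terms $\mathrm{rep}(c_i)$. A long gap is divided arbitrarily into *chunks* with lengths in $[G,2G)$, whose packed representations are the items.

The term for $x$ is $a\cdot(\mathrm{rep}(x),\mathrm{pool})$, where $a$ records $|\mathrm{rep}(x)|$.

**Lemma 4.5.** *This term has size at most $n+O(\log N)$. The bound still holds if each open node, listed node and AVL node stores $O(\log N)$ further bits.*

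*Proof.* The string $x$ is partitioned into maximal packable nodes, chunks, and the marker occurrences of open nodes and fans. By (2), a code is at most one bit longer than its string. An open node stores its marker verbatim. There are three disjoint sources of savings.

- A fan with $j\ge2$ occurrences has $j+1$ items and saves $(j-1)L\ge(j+1)\lambda$ bits.
- A uniform string of length at least $G$ is a gap with probability at most $(1-\rho)^{G/L}\le2^{-\lambda}$. The spill of a chunk is therefore below $2^{\kappa-\lambda}$, which saves $\lambda$ bits.
- Call an open node *minimal* if both children are packable. One of them has $\mu_v(s_i)<2^{1-\lambda}$. By (2), its spill saves at least $\lambda-2$ bits.

Let $W$ be the number of items plus the number of minimal open nodes. The savings are at least $(\lambda-2)W$.

Every non-packable node has a listed node or a minimal open node in its subtree. Hence there are $O(DW)$ non-packable nodes, and $O(DW+1)$ heads. There are $O(W)$ pool entries. All remaining overhead is thus $O(W\log^2N+\log N)$ bits, with a constant independent of $c$. For large $c$, the savings cover the first term. ∎

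### 4.4 Cutting and Gluing

The *left form* of a string $y$ is its decomposition $y=\Gamma_1\cdots\Gamma_a\,g$ into *groups* and a final gap. The group $\Gamma_1$ ends with the last occurrence of the highest marker of $y$, and the rest of $y$ is decomposed recursively. The markers of successive groups have decreasing priorities.

A group with marker $u$ has the form $c_1u\cdots c_ju$, and we call the $c_i$ its *pieces*. The group is *single* if $j=1$. We hold a single group as $u$ and $\mathrm{rep}(c_1)$, and any other group as $u$ and a list. We hold the gap as $\mathrm{rep}(g)$. The *right form* is the mirror image.

**Lemma 4.6.** *Let $x=y\,b\,y'$ with $|b|\le1$. Polylog steps and time suffice to convert $\mathrm{rep}(x)$ into the left form of $y$, the string $b$, and the right form of $y'$ (Cut), and to convert back (Glue).*

*Proof.* Call a marker occurrence *straddling* if it lies in neither $y$ nor $y'$. Any two such occurrences would overlap, so there is at most one. It lies in $g\,b\,g'$, where $g$ and $g'$ are the gaps of the two forms. We find it by reading $O(L)$ bits.

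Let $u$ be the highest marker among those of the two outermost groups and the straddling occurrence. The children of the root of $T(x)$ are, in order:

- the pieces of the outermost left group, if its marker is $u$;
- one or two *inner* children;
- the pieces of the outermost right group, if its marker is $u$.

There are two inner children exactly when the straddling marker is $u$, and then that occurrence separates them. Each inner child again consists of left groups, a middle string with at most one marker, and right groups. The description thus applies recursively, until it reaches a gap. Call the root and all inner children *seam nodes*. They lie on at most two root-to-leaf paths.

Glue builds the seam nodes from the bottom up. At a fan it joins $O(1)$ lists and items. At a binary node it tests packability from the children's heads, and then applies Lemma 4.4 or writes an open head. Cut follows the lengths from the top down and reverses these actions. Finally, splitting or concatenating gaps takes $O(1)$ list operations and the re-encoding of $O(1)$ chunks. ∎

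Insert and Delete each consist of a Cut followed by a Glue with a different $b$. To split a string, we Cut it and Glue each form to an empty form. To concatenate two strings, we Cut them at their ends and Glue once. Move takes $O(1)$ splits and concatenations. So does Summary, which splits off the substring and reads its head. **Each of these operations is therefore a rewrite with polylog steps.**

### 4.5 Displacement of a Single-Bit Edit

Let $f(z)$ count the binary nodes of $T(z)$ all of whose ancestors are binary. The contents of listed nodes are in the pool, so $|\mathrm{rep}(z)|\le(1+f(z))\cdot\mathrm{polylog}$.

**Claim 4.7.** *If $z$ has $\delta$ distinct markers and their order is uniformly random, then $\mathbb E f(z)\le\delta$.*

*Proof.* We use induction on $\delta$; the case $\delta=0$ is trivial. Suppose $\sigma$ markers occur exactly once. The root is binary with probability $\sigma/\delta$. Given its marker, the other markers are uniformly ordered. The numbers of distinct markers in the two children sum to at most $(\sigma-1)+2(\delta-\sigma)$. Hence $\mathbb E f(z)\le(\sigma/\delta)(2\delta-\sigma)\le\delta$. ∎

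**Lemma 4.8.** *Insert and Delete have polylog expected displacement.*

*Proof.* The old and new strings have the same two forms. Each has at most one straddling marker, which does not depend on $\pi$. Call a seam node or a group *high* if its marker has higher priority than all of these straddling markers.

By the proof of Lemma 4.6, the high seam nodes form the same path from the root in both trees. They have the same pieces on the same sides. We release pool names only at the end of an operation. Thus a piece or chunk that remains an item keeps its name, and so does the inner child of each high fan. A change between the packed and open formats affects only polylog single bits.

Groups with two or more pieces stay in the pool. It follows that all parts are stationary, except those inside the pieces of single groups that are not high, and those inside $O(1)$ short gaps.

Fix a straddling marker $u^*$. Let $X$ be the sum of $f$ over the pieces of the single left groups of priority at most $\pi(u^*)$. There are at most $D$ groups on each side. By symmetry, it suffices to show that $\mathbb EX=O(\log N)$.

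**Uniform priorities.** Scan $y$ from right to left, and let $a_1,\dots,a_m$ be its distinct markers in order of appearance. Its groups correspond to the records. Let $E_t$ be the event that

- $t=m$ or $a_{t+1}$ is a record, and
- $\pi(u^*)\ge\max_{i\le t}\pi(a_i)$.

Every group counted in $X$ corresponds to one $t$ for which $E_t$ holds, and its marker is the highest of $a_1,\dots,a_t$. Condition on $E_t$ and on which marker this is. The string of the group is then fixed. It contains only markers among $a_1,\dots,a_t$, and the other $t-1$ of these are uniformly ordered. By Claim 4.7, the group contributes at most $t$ in expectation.

We always have $\Pr[E_t]\le1/t$. Suppose that $t<m$ and $a_{t+1}\ne u^*$. Then $E_t$ requires $u^*$ and $a_{t+1}$ to be the two highest elements of $\{a_1,\dots,a_{t+1},u^*\}$, so $\Pr[E_t]\le2/t^2$. Therefore $\mathbb EX\le2+\sum_{t\le m}2/t=O(\log N)$.

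**Hashed priorities.** Write $X=\sum_jI_j$, where $I_j$ indicates that the marker occurrence $j$ of $y$ is counted. Consider the two scans of $y$ that start at $j$, and the one-element sequence $(u^*)$. Their record pattern determines the node of $j$ in $T(y)$ and all its ancestors, and hence which of them are binary.

Let $u$ be the last record of the rightward scan. Then $I_j=1$ exactly when $u$ is not the marker at $j$, $\pi(u)\le\pi(u^*)$, and all nodes from that of $j$ up to that of $u$ are binary. So $I_j$ is a function of the record pattern. By Lemma 4.1, using hashed priorities changes $\mathbb EX$ by at most $N^{-9}$. ∎

To compute the summary of a prefix, we Cut, combine the summaries in the left form, and undo the steps. This has displacement zero, and it provides rank and access. Lemmas 3.3, 4.5, 4.6 and 4.8 now give the subroutine needed in Section 5.

**Lemma 4.9.** *The guarantees of Theorem 1.1 hold for the operations Insert, Delete, access and rank.*

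## 5 Terms via Content Addressing

We now remove the dependence on displacement.

**Lemma 5.1.** *Fix a sequence of at most $N$ rewrites with polylog steps each, starting from the empty term. Conditioned on an event of probability $1-O(N^{-2})$, they can be executed in polylog expected time each. The space in use is at most the size of the current term plus polylog.*

We prove this in the next two subsections. Let $\mathbb F$ be the field with $N^{10}$ elements. Here a *word* is an element of $\mathbb F^2$, and has $B=20\log N$ bits.

### 5.1 Cells and Pages

There is one *cell* of order $0$, and it is empty. A cell of order $j\ge1$ is a triple $(w,c_0,c_1)$, consisting of a word and two cells of order $j-1$. A *page* of order $j$ is a word together with a cell of order $j$, so it holds $2^j$ words. Two pages of the same order *merge* into one page of the next order by the bijection
$$(w_0,c_0),\ (w_1,c_1)\ \longmapsto\ (w_0,\,(w_1,c_0,c_1)).$$

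The *handle* of a term $X$ consists of $|X|\bmod B$ loose bits, and one page for each $1$ in the binary expansion of $\lfloor|X|/B\rfloor$. A single bit is its own handle.

To form the handle of $(X,Y)$, concatenate the loose bits of $X$ and $Y$. If there are at least $B$, the first $B$ become a carry page of order $0$. Then process the orders $j=0,1,\dots$, as in a binomial queue [Vui78]. List the pages of order $j$ that are present: that of $X$, that of $Y$, and the carry. If there are at least two, merge the first two into the next carry.

The pattern of merges depends only on $|X|$ and $|Y|$. It can therefore be reversed when $|X|$ is supplied. Thus every step of a rewrite becomes $O(\log N)$ merges or inverse merges, and the handle of a term depends only on the term.

### 5.2 Storage Structure

The following layout combines hash-consing [Got74] with the navigation by sorted order used in the Burrows–Wheeler transform and its version for trees [BW94, FLMM09].

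**Keys.** For each order $j$, sample independent uniform vectors $\alpha_j\in\mathbb F^3$ and $\beta_j\in\mathbb F^4$. The empty cell has key $(0,0)$. Consider a cell of order $j$ with word $(w',w'')$, whose children have keys $(\phi_0,\psi_0)$ and $(\phi_1,\psi_1)$. Its *key* is the word $(\phi,\psi)$, where
$$\phi=w'+\langle\alpha_j,(w'',\phi_0,\phi_1)\rangle,\qquad\psi=w''+\langle\beta_j,(\phi_0,\psi_0,\phi_1,\psi_1)\rangle.$$
Given the children's keys, the word and the key determine each other.

**Claim 5.2.** *Fix two different cells of order $j$.*

*(a) Their values of $\phi$ agree with probability at most $j/|\mathbb F|$ over $\alpha$.*

*(b) For every fixed $\alpha$, their keys agree with probability at most $j/|\mathbb F|$ over $\beta$.*

*Proof.* Both parts use induction on $j$. For (a), the two tuples $(w',w'',\phi_0,\phi_1)$ differ except with probability $(j-1)/|\mathbb F|$. If they differ only in $w'$, the values of $\phi$ differ. If they differ elsewhere, $\alpha_j$ makes the values agree with probability $1/|\mathbb F|$.

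For (b), cells with the same children have different words, and hence different keys. Otherwise the tuples of children's keys differ except with probability $(j-1)/|\mathbb F|$. Then $\beta_j$ makes the values of $\psi$ agree with probability $1/|\mathbb F|$. ∎

The rewrites create at most $N^2$ cells. By (b), except with probability $N^{-5}$, any two of them with the same order and key are identical. We assume this from now on.

**Layout.** The *top* cells are those that belong directly to the pages of the handles currently held. The *live* cells are the top cells and their descendants, counted with multiplicity. Working space holds the loose bits, the words of these pages, and the keys of the top cells.

For each $j\ge1$, we store a sequence $A_j$ with the following invariant.

> List the live cells of order $j+1$ by nondecreasing key. Then $A_j$ consists of the keys of the two children of each, in this order.

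Ties do not matter, since tied cells have the same children. Each entry of $A_j$ stands for one cell, and is as long as the word of that cell. The total length of the sequences is therefore at most the total size of the terms held.

**Merges.** The keys of the live cells of order $j$ are the entries of $A_j$, together with polylog many top keys. Let $t_j(y)$ be the number of these keys that are smaller than $y$.

Suppose a merge creates a cell of order $j\ge2$ with key $y$. We insert the keys of its children after position $2t_j(y)$ of $A_{j-1}$. The children cease to be top cells, but they remain live. Hence no other sequence changes.

To invert the merge, we read and delete positions $2t_j(y)+1$ and $2t_j(y)+2$ of $A_{j-1}$. These give the children's keys, from which we recover the word. For $j=1$ the children are empty, and no sequence changes.

**Storing the sequences.** It remains to support insertion, deletion, access and counting smaller entries in $A_j$. We use a wavelet matrix [CNO15], which has $B$ rows of $|A_j|$ bits. The first row contains the least significant bits of the entries. The entries are then stably partitioned by this bit, zeros first. The second row contains their next bits in the new order, and so on.

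An entry preceded by $p$ others in one row is preceded in the next order by
$$\mathrm{rank}_0(p)\ \text{ entries if its bit is }0,\qquad\mathrm{rank}_0(|A_j|)+\mathrm{rank}_1(p)\ \text{ entries if its bit is }1.$$
Following this map reads, inserts or deletes an entry with $O(B)$ operations on rows. The partitions together perform a radix sort. So if we start at $p=0$ and follow the bits of $y$, we end at the number of entries smaller than $y$.

We concatenate all rows of all sequences into one bit string, and keep the lengths in working space. We store this string by Lemma 4.9, with parameter $N^2$ and an independent seed. Once the other seeds are fixed, it receives a fixed sequence of at most $N^2$ operations, polylog of them per rewrite. Its length is at most the size of the current term plus polylog. This proves Lemma 5.1. ∎

### 5.3 Move, Equal, Link and Cut

*Proof of Theorem 1.1.* Represent $x$ by the term of Section 4, and store this term by Lemma 5.1. Lemmas 4.5 and 4.6 give the theorem for Insert, Delete, Move and Summary.

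To support Equal, define the *digest* of a handle by replacing the cell in each of its pages with that cell's value of $\phi$. The digest has polylog length and is available in working space. Define a string $\mathrm{text}(z)$ over the four symbols $0$, $1$, $[$ and $]$ as follows.

- If $z$ is a gap, then $\mathrm{text}(z)=z$.
- If $z$ is a packable binary node, then $\mathrm{text}(z)$ is its head and the digest of its body, enclosed in brackets.
- Otherwise, $\mathrm{text}(z)=\mathrm{text}(c_0)\,u\cdots u\,\mathrm{text}(c_j)$.

This string depends only on $z$, $\pi$ and $\alpha$. In particular, it does not depend on chunk boundaries, AVL shapes or pool names.

The *fingerprint* of a text is its length, together with its value as a polynomial at a random point $\chi\in\mathbb F$ [KR87]. Each open node, listed node and AVL node stores the fingerprint of the text it spans, as Lemma 4.5 permits. For packable nodes we compute it on demand. Fingerprints compose under concatenation, so Cut and Glue can maintain them. Equal splits off each substring in turn, reads its fingerprint, and restores $x$. It then compares the two fingerprints.

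Equal strings have equal fingerprints. Suppose two different strings have equal texts. Then two different packable nodes in them have the same head and digest. The head and the handle of the body determine the string, by the decoding procedure. So two different cells of the same order have the same $\phi$.

Packed bodies contain no fingerprints, so their cells are independent of $\alpha$. By Claim 5.2(a), a union bound over $N$ queries and $N^2$ pairs of nodes shows that this happens with probability at most $N^{-6}$. The texts are independent of $\chi$ and have length at most $N^2$. So the probability that any query compares different texts with equal fingerprints is at most $N^{-7}$.

The rewrites now depend on $\pi$, $\alpha$ and $\chi$. They do not depend on $\beta$, or on the seed used for Lemma 4.9. The proof of Lemma 5.1 used only these last two sources of randomness, so it still applies. The total failure probability is $O(N^{-2})\le1/N$, and conditioning on success changes the bounds on expected time by a constant factor. ∎

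*Proof of Theorem 1.2.* Store the $2n$ parentheses of the forest, writing $1$ for an opening parenthesis. Inserting or deleting a node edits two bits. Link and cut each move the substring of one subtree. Two ordered subtrees are the same exactly when their substrings are equal.

As in [NS14], the other queries and the translation of preorder numbers reduce to $O(1)$ of the following: rank, select, minimum prefix excess in a range, and finding the nearest position on either side whose prefix excess is at most a given value. Each takes $O(\log N)$ Summary queries by binary search. Apply Theorem 1.1 with parameter $N^2$. ∎

## A Proof of the Counting Lemma

We prove Lemma 4.2.

**Short gaps.** Dynamic programming over position and excess counts the primitive Dyck words with a given prefix. This lets us rank and unrank markers, and count the markers with a given prefix.

Consider the tilings of a string by single bits of weight $1$ and marker occurrences of weight $-1$. The weight of a tiling is the product of the weights of its tiles. Occurrences are disjoint, so the total weight is $1$ for a gap and $0$ for any other string.

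A dynamic program over position, excess and drop sums these weights over all strings with a given prefix and summary. It takes $\operatorname{poly}(G)$ time. This counts the gaps with any given prefix, which suffices for ranking and unranking.

For the rest of the proof, let $z$ be a uniform $\ell$-bit string. Let $E$ be any event that depends only on which markers occur where in $z$. Write
$$P_E(e)=\Pr[E,\ \mathrm{excess}=e],\qquad F_E(e,d)=\Pr[E,\ \mathrm{excess}=e,\ \mathrm{drop}\le d].$$

**Step 1: Eliminate the drop.** If $d<\max(0,-e)$, then $F_E(e,d)=0$. Otherwise,
$$F_E(e,d)=P_E(e)-P_E(e+2d+2).\tag{5}$$
Indeed, the indicator of $E$ is a linear combination of indicators of events of the form "these markers occur at these disjoint positions". Conditioned on such an event, deleting the specified occurrences leaves a uniform string with the same excess and drop. For that string, (5) is the reflection principle. The identity follows by linearity.

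**Step 2: Few frequencies matter.** Let $\hat P_E(\theta)=\mathbb E[\mathbf 1_E\exp(i\theta\cdot\mathrm{excess})]$. Take $m=\lfloor\ell/(2L)\rfloor$ disjoint blocks of $2L$ bits. Call the $L$-th bit of a block *free* if no marker covers it under either of its two values. This depends only on the other bits of the block, and has probability at least $1-2L\rho\ge1/2$.

Reveal all bits except the free ones. This determines $E$, and leaves the free bits independent and uniform. Hence
$$|\hat P_E(\theta)|\le\Big(\frac{1+|\cos\theta|}2\Big)^m\le\exp(-m\sin^2\theta/4).$$

Let $\Lambda=10L$ and $V=\lceil\sqrt{2\ell\Lambda}\rceil$. By Hoeffding's inequality, the excess lies outside $[-V,V]$ with probability at most $2\exp(-\Lambda)$. For $|e|\le V$, Fourier inversion modulo $2V+1$ gives
$$P_E(e)=\frac1{2V+1}\sum_{j=0}^{2V}\hat P_E(\theta_j)\exp(-i\theta_je)\ \pm\ 2\exp(-\Lambda),\qquad\theta_j=\frac{2\pi j}{2V+1}.$$
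Discard the terms with $m\sin^2\theta_j>4\Lambda$. This adds error at most $\exp(-\Lambda)$ and leaves $O(\Lambda\sqrt L)$ terms. So $P_E$ is everywhere within $3\exp(-\Lambda)$ of a function that vanishes outside $[-V,V]$, and inside it is a sum of polylog many exponentials.

**Step 3: Compute the coefficients.** We need two kinds of events. The event $E_v$ says that no marker has priority $v$ or higher. The event $E_{v,p}$ says that $z$ is binary with priority $v$, and that its left child has length less than $p$.

Fix $\theta$, and let $g(\ell)=\hat P_{E_v}(\theta)$ for strings of length $\ell$. Append one bit to a string satisfying $E_v$, and subtract the results that end in a forbidden marker. Markers do not overlap and have excess zero, so for $\ell\ge1$,
$$g(\ell)=\cos\theta\cdot g(\ell-1)-(Q-v)2^{-L}g(\ell-L).$$
Here $g(0)=1$, and $g$ vanishes on negative arguments. Similarly,
$$\hat P_{E_{v,p}}(\theta)=2^{-L}\sum_{j<p}g(j)\,g(\ell-L-j).$$

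Let $A$ be the $L\times L$ companion matrix of the recurrence, so that $g(\ell)=(A^\ell)_{11}$. Let $U$ have a single $1$, in position $(1,1)$. The last sum equals $(S_pA^{\ell-L-p+1})_{11}$, where $S_p=\sum_{j<p}A^jUA^{p-1-j}$ is the upper right block of $\begin{pmatrix}A&U\\0&A\end{pmatrix}^p$.

Every column of a power of $A$ is either a unit vector, or a vector of values of $g$ scaled by a factor of absolute value at most $1$. Its entries are thus bounded by $1$, and those of $S_p$ by $N$. Repeated squaring therefore loses only $O(\log^2N)$ bits of precision. All coefficients can be computed to polylog many bits in polylog time.

**Step 4: Sum over the rules.** We obtain $\mu_v(s)$ as $F_{E_v}(e,d)-F_{E_v}(e,d-1)$. For $r=(v,p,e_0,d_0,d_1)$, the earlier rules of priority $v$ fall into three classes. Let $F_0$ and $F_1$ denote $F_{E_v}$ for lengths $p$ and $\ell-L-p$.

- The rules with a smaller $p$ have total mass $F_{E_{v,p}}(e,d)-F_{E_{v,p}}(e,d-1)$.
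- The rules with the same $p$ and a smaller $e_0$ have total mass $2^{-L}(Y_d-Y_{d-1})$, where
$$Y_d=\sum_{-N\le e'<e_0}F_0(e',d)\,F_1(e-e',\,d+e').$$
By (5) and Step 2, the range splits into $O(1)$ intervals, on each of which the summand is approximated by polylog many exponentials in $e'$. We sum these geometric series by repeated doubling.
- The rules with the same $p$ and $e_0$ are indexed by the pairs $(d_0',d_1')$ that precede $(d_0,d_1)$. Those of positive mass satisfy $\max(d_0',d_1'-e_0)=d$. This set is a signed combination of $O(1)$ rectangles, so its mass is obtained from $O(1)$ values of $F_0$ and $F_1$.

The total error is $\operatorname{poly}(N)\exp(-\Lambda)\le\eta$. ∎

## B The Priority Family

We prove Lemma 4.1, using two Feistel rounds in the manner of [NR99]. We need the following fact from [EGL+98], and recall its short proof.

**Claim B.1.** *For $k$-wise independent events, the probability that none occurs is within $2^{-\Omega(k)}$ of its value under full independence.*

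*Proof.* Let $S$ be the sum of their probabilities. If $S\le k/10+1$, inclusion–exclusion truncated at order $k$ has error at most $S^k/k!=2^{-\Omega(k)}$. Otherwise, apply this to a subfamily whose sum lies in $[k/10,k/10+1]$. It shows that both probabilities are $2^{-\Omega(k)}$. ∎

*Proof of Lemma 4.1.* Write $Q=q^2$, where $q=2^{\Theta(\log^2N)}$ is a power of two. Identify each marker, through its rank, with a pair $(a,a')\in\mathbb F_q^2$. Sample $\zeta\in\mathbb F_q$ and a uniform polynomial $g$ of degree less than $k$, where $k$ is a sufficiently large multiple of $\log^3N$. Define
$$\pi(a,a')=(a+g(a''),\ a''),\qquad\text{where }a''=a'+\zeta a,$$
and order these pairs lexicographically. This is a bijection, and both directions take polylog time.

Except with probability $O(N^2/q)$, the distinct markers of the three sequences have distinct values of $a''$. Fix such a $\zeta$. The first coordinates of their priorities are then uniform and $k$-wise independent.

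Suppose first that these coordinates are fully independent. Except with probability $O(N^2/q)$ they are distinct, and then their order is uniform. Under a uniform order, the $i$-th distinct marker of a sequence is a record with probability $1/i$, independently for different $i$. So the number $Y$ of records satisfies $\mathbb E2^Y\le N+1$, and $\Pr[Y>D]\le N^{-18}$.

A *certificate* specifies at most $D$ positions in each sequence, and the first coordinates of the priorities at these positions. It *holds* if these are exactly the record positions and the coordinates are correct. There are $2^{O(\log^3N)}$ certificates. At most one holds, and it determines the record pattern. Under full independence, one holds with probability at least $1-N^{-17}$.

The event that a given certificate holds is a conjunction of conditions on individual markers. By Claim B.1, its probability changes by $2^{-\Omega(k)}$ under $k$-wise independence. These changes sum to at most $N^{-17}$ over all certificates, which proves both assertions. ∎
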